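\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\kk{\Bbbk}
\newcommand\KK{\mathbb K}
\newcommand\hh{[\![\hbar]\!]}
\newcommand\OO{\mathcal O}
\newcommand\DD{\mathcal D}
\newcommand\fg{\mathfrak g}
\newcommand\rmH{\mathrm H}
\newcommand\Lt{\otimes^{\mathbb L}}
\newcommand\Sk{\mathrm{Sk}}
\newcommand\SSk{\mathcal S\mathrm k}
\newcommand\Skalg{\mathrm{SkAlg}}
\newcommand\Skcat{\mathrm{SkCat}}
\newcommand\SSkcat{\mathcal S\mathrm{kCat}}
\newcommand\Int{\mathrm{int}}
\newcommand\Loc{\mathrm{Loc}}
\DeclareMathOperator{\Hom}{Hom}
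\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\DR}{DR}

\title{Derived skein modules and Donaldson--Thomas cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gunningham, Jordan and Safronov conjectured that skein modules of closed 3-manifolds are computed by the Donaldson--Thomas sheaf on the representation variety. We prove this after $\hbar$-adic completion, in every homological degree, for every connected closed oriented 3-manifold and every connected reductive group. For semisimple groups we also prove the completed form of the Gunningham--Safronov conjecture on derived skein modules and character stacks. For ordinary skein modules, with no completion, we obtain one of the two conjectured inequalities, and we show that degree zero Donaldson--Thomas cohomology counts exactly the skein invariants with values in $\C\hh$. The main tool is a theorem on the regularity at infinity of algebraic deformation quantization modules.
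\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Skein modules and the DT sheaf}

Let $M$ be a connected closed oriented 3-manifold and $G$ a connected complex reductive group. The representation variety $R_G(M)=\Hom(\pi_1M,G)$ has been quantized in two very different ways. The first gives the skein module $\Sk_G(M)$, spanned by ribbon graphs in $M$ modulo the local relations of the quantum group. The second gives the cohomology of the Donaldson--Thomas (DT) sheaf $\phi_R$, a perverse sheaf glued from vanishing cycles \cite{BBDJS15,Bus14}. For $G=\mathrm{SL}_2$ this is the framed sheaf-theoretic Floer cohomology of Abouzaid--Manolescu \cite{AM20}. The sheaf $\phi_R$ descends to a perverse sheaf $\phi_\Loc$ on the character stack $\Loc_G(M)=[R_G(M)/G]$.

DT cohomology is graded. Its counterparts in skein theory are the derived skein module $\SSk_G(M)$ and the internal derived skein module $\SSk^\Int_G(M-\mathbb B)$ of the complement of a ball, as developed by Bai \cite{Bai26}.

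\begin{conj}\label{conj}
For generic $q$, and after extension of scalars:
\begin{enumerate}
\item (\cite{GJS23,GS26}) $\Sk_G(M)\cong\rmH^0(R_G(M),\phi_R)$.
\item (\cite[Remark 1]{GJS23}, \cite[\S6.1]{Bai26}) $\rmH_\bullet(\SSk^\Int_G(M-\mathbb B))\cong\rmH^{-\bullet}(R_G(M),\phi_R)$.
\item (Gunningham--Safronov, see \cite[\S6.1]{Bai26}) $\rmH_\bullet(\SSk_G(M))\cong\rmH_\Delta^{-\bullet}(\Loc_G(M),\phi_\Loc)$, where $\rmH_\Delta$ is renormalized cohomology.
\end{enumerate}
\end{conj}

The evidence comes from special families. Detcherry--Kalfagianni--Sikora \cite{DKS25} and Kitaeff \cite{Kit25} compute Kauffman bracket skein modules of certain manifolds with finitely many characters, and Bai checks (3) for $S^3$ and $S^2\times S^1$.

The closest general result is due to Gunningham--Safronov \cite{GS26}. They prove that the DT sheaf of a Lagrangian intersection is the derived tensor product of the \emph{canonical analytic} quantizations of the two Lagrangians; see also Pridham \cite{Pri25}. Skein theory provides \emph{algebraic} quantizations, and in \cite{GS26} the comparison of the two tensor products is left as an open problem. We solve that problem here. Its prototype is the theorem of Sabbah--Saito \cite{SS14}, conjectured by Kontsevich, which treats the zero section and the graph of $dF$ in a cotangent bundle.

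\subsection{Why complete?}\label{why}

Put $\kk=\C\hh$, $\KK=\C(\!(\hbar)\!)$ and $q=e^\hbar$. A subscript $\hbar$ denotes $G$-skein theory over $\kk$. For a Heegaard splitting $M=H_1\cup_\Sigma H_2$, the axioms of \cite{Bai26} lead to the formulas
\begin{align}
\SSk^\Int_\hbar(M-\mathbb B)&=\Sk^\Int_\hbar(H_1)\Lt_{\Skalg^\Int_\hbar(\Sigma^\circ)}\Sk^\Int_\hbar(H_2),\label{defint}\\
\SSk_\hbar(M)&=\underline{\Sk}_\hbar(H_1)\Lt_{\SSkcat_\hbar(\Sigma)}\underline{\Sk}_\hbar(H_2).\label{defsk}
\end{align}
Here $\Sigma^\circ$ is $\Sigma$ minus a disk, $\SSkcat_\hbar(\Sigma)$ is the factorization homology DG category, and $\underline{\Sk}_\hbar(H_i)$ is the module of relative skeins. We take these formulas as definitions, so nothing below depends on the existence of a model for the axioms. In \eqref{defsk} we stabilize the splitting until its genus is at least $2\dim G$.

Inverting $\hbar$ in these complexes gives the generic derived skein modules, extended to $\KK$. Deformation quantization instead completes $\hbar$-adically first, and inverts $\hbar$ afterwards. For Lagrangian intersections in general it is the second procedure that can be compared with vanishing cycles. For instance, $F=x+x^2y$ has no critical point on $\mathbb A^2$. The completed complex $(\Omega^\bullet(\mathbb A^2)(\!(\hbar)\!),\hbar d+dF)$ is acyclic, whereas $(\Omega^\bullet(\mathbb A^2)\otimes\KK,\hbar d+dF)$ has one-dimensional cohomology.

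\subsection{This paper: the comparison theorems}

We prove the following. A hat denotes derived $\hbar$-adic completion.
\begin{itemize}
\item \textbf{Framed comparison.} (Theorem \ref{framed}) For every connected reductive $G$,
\[\rmH_\bullet\big(\widehat{\SSk}{}^\Int_\hbar(M-\mathbb B)\big)[\hbar^{-1}]\cong\rmH^{-\bullet}(R_G(M),\phi_R)\otimes\KK.\]
\item \textbf{Equivariant comparison.} (Theorem \ref{equivariant}) For every semisimple $G$,
\[\rmH_\bullet\big(\widehat{\SSk}_\hbar(M)\big)[\hbar^{-1}]\cong\rmH_\Delta^{-\bullet}(\Loc_G(M),\phi_\Loc)\otimes\KK.\]
\item \textbf{Ordinary skein modules.} (Theorem \ref{ordinary}) For every connected reductive $G$, the $\kk$-valued invariants of ribbon graphs in $M$ that satisfy the skein relations form a free module of rank $\dim\rmH^0(R_G(M),\phi_R)$. In particular
\[\dim\Sk_G(M)\ge\dim\rmH^0(R_G(M),\phi_R).\]
\item \textbf{Regularity at infinity.} (Theorems \ref{regular} and \ref{general}) Under a first-order normalization, the specialization of one quantized algebraic Lagrangian along another is a regular holonomic algebraic D-module. The intersection may be singular, non-reduced and non-compact.
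\end{itemize}

We do not claim Conjecture \ref{conj} in its uncompleted form. Section \ref{consequences} shows that the only obstruction to it is the presence of $\hbar$-divisible submodules.

The proof overcomes three difficulties. First, an algebraic quantization can be irregular at infinity, and then algebraic and analytic cohomology differ. We show that a condition modulo $\hbar^2$ rules this out, and we verify the condition by taking mirror images of skeins. Second, the skein quantization could differ globally from the canonical one, which would twist $\phi_R$ by a local system. We exclude this using weights in mixed Hodge theory. Third, the derived skein module is sensitive to the 3-handle. We treat this by turning a resolution over the skein category into a resolution of a D-module on $[G^g/G]$ by induced D-modules.

\subsection{Notations}

\begin{itemize}
\item ``Torsion'' and ``complete'' refer to $\hbar$ unless stated otherwise. We write $\widehat C=\mathrm{Rlim}\,C\Lt_\kk\kk/\hbar^n$. A map that is a quasi-isomorphism modulo $\hbar$ becomes one after completion.
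\item An \emph{isogeny} is a map whose kernel and cokernel are killed by a power of $\hbar$. A map of complexes is an isogeny if it is so on each homology group.
\item A complete torsion-free algebra with Noetherian reduction is Noetherian, and its finitely generated modules are complete. Suppose a map $R\to R'$ of such algebras is flat modulo $\hbar$, and $P$ is a finitely generated torsion-free $R$-module. By Nakayama's lemma, $R'\Lt_RP$ is a torsion-free module in degree $0$. We refer to this as \emph{base change}.
\item ``Regular holonomic'' has its algebraic meaning \cite[Ch.~6]{HTT08}, which includes regularity at infinity. By the curve criterion it can be checked on a Zariski open cover.
\item The quantum group $U_\hbar\fg$ is attached to a nondegenerate $t\in(\mathrm{Sym}^2\fg)^G$, and its ribbon element is $1$ modulo $\hbar$.
\end{itemize}

\subsection{Outline}

Sections \ref{setting}--\ref{comparison} concern general quantized Lagrangians. Section \ref{setting} constructs the specialization, Section \ref{regularity} proves that it is regular, and Section \ref{comparison} identifies it with the DT sheaf. Sections \ref{internal} and \ref{handle} prove the two comparison theorems. Section \ref{consequences} returns to uncompleted skein modules.

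\section{Deformation quantization setting}\label{setting}

\subsection{Quantized Lagrangian pairs}

Let $X$ be a smooth affine Poisson variety and $S\subset X$ the open set where the bracket is nondegenerate. Let $L_1,L_2\subset X$ be smooth closed subvarieties that lie in $S$ and are Lagrangian there. Put $Z=L_1\cap L_2$ and $\xi_f=\{f,-\}$.

\begin{defn}
A \emph{quantized Lagrangian pair} consists of a $\kk$-algebra $A=\OO(X)\hh$ deforming $\OO(X)$, with $[a,b]\equiv\hbar\{a,b\}$ modulo $\hbar^2$, together with a right module $M_1=\OO(L_1)\hh$ and a left module $M_2=\OO(L_2)\hh$ deforming the usual module structures. The product of $A$ and its action on $M_1$ are required to be series of bidifferential operators. We write $u_i=1\in M_i$.
\end{defn}

A \emph{Jordan splitting} is a $\C$-linear section $s:\OO(X)\to A/\hbar^2$ with
\begin{equation}\label{jordan}
s(f)s(f')=s(ff')+\tfrac\hbar2\{f,f'\}.
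\end{equation}
Two Jordan splittings differ by $\hbar$ times a derivation. On $S$ the difference is therefore $f\mapsto\hbar\beta(\xi_f)$ for a 1-form $\beta$, which need not be closed.

Choose $s$ and volume forms $v_i$ on $L_i$. If $f$ vanishes on $L_i$ then $\xi_f$ is tangent to $L_i$, and we define functions on $L_i$ by
\begin{equation}\label{defect}
\alpha_1(\xi_f)=\hbar^{-1}u_1s(f)+\tfrac12\dv_{v_1}(\xi_f|_{L_1}),\qquad
\alpha_2(\xi_f)=\hbar^{-1}s(f)u_2-\tfrac12\dv_{v_2}(\xi_f|_{L_2}).
\end{equation}
By \eqref{jordan} and the identity $\dv(f'\xi)=f'\dv\xi+\xi(f')$, the right hand sides are $\OO(X)$-linear in $f$. So they define 1-forms $\alpha_i$ on $L_i$, which we call the \emph{defects}. They measure the failure of the classical transport equation; compare \cite{DS07,BGKP16}. The following rules are immediate:
\begin{equation}\label{rules}
\begin{array}{lll}
s\mapsto s+\hbar\beta(\xi_{(-)}) &\text{gives}& \alpha_i\mapsto\alpha_i+\beta|_{L_i},\\
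(u_1,u_2)\mapsto(u_1e^{h_1},e^{h_2}u_2) &\text{gives}& (\alpha_1,\alpha_2)\mapsto(\alpha_1-dh_1,\alpha_2+dh_2),\\
v_2\mapsto wv_2 &\text{gives}& \alpha_2\mapsto\alpha_2-\frac12d\log w.
\end{array}
\end{equation}
The same definitions and rules apply in the formal and analytic settings.

\begin{defn}
The pair is \emph{normalized} if it is equipped with a Jordan splitting $s$ and algebraic volume forms $v_1,v_2$ for which $\alpha_1=\alpha_2=0$.
\end{defn}

Until the end of Section \ref{comparison} we fix a normalized pair.

\subsection{Specialization along \texorpdfstring{$L_1$}{L1}}

This construction is due to Kashiwara--Schapira \cite[\S7.1]{KS12}, and was applied to skein modules in \cite{GJS23}.

Write $L=L_1$. Let $D$ be the ring of differential operators on $L$, let $\DD=D\hh$, and let $\omega$ be the right $D$-module of top forms. Identify $M_1$ with $\omega\hh$ using $v_1$. The action on $M_1$ is then a homomorphism $A\to\DD$. Put $I=\ker(A\to\OO(L))$. Then $I$ maps into $\hbar\DD$, so the homomorphism extends to
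\[B=\bigcup_k\hbar^{-k}I^k\subset A[\hbar^{-1}].\]
Since $L$ is coisotropic we have $[I,I]\subset\hbar I$, and hence $[I^j,I^k]\subset\hbar I^{j+k-1}$.

\begin{lem}\label{rees}
Division by $\hbar^k$ induces an isomorphism $I^k/I^{k+1}\cong D_{\le k}$. The ring $B$ is Noetherian and its completion is $\DD$. Consequently $\DD[\hbar^{-1}]$ is flat over $A$.
\end{lem}
\begin{proof}
If $a\in I$ reduces to $f$, then $\hbar^{-1}a$ reduces to a first-order operator with symbol $\xi_f|_L$. This identifies $I/(I^2+\hbar A)$ with the module $T_L$ of vector fields. The module $I^k/(I^{k+1}+\hbar I^{k-1})$ is a quotient of $\mathrm{Sym}^kT_L$. It maps to $D_{\le k}/D_{\le k-1}=\mathrm{Sym}^kT_L$, and the composite is the identity. The first claim follows by induction on $k$. Passing to the colimit gives $B/\hbar B=D$, so $\widehat B=\DD$.

Choose generators $a_j$ of $I$ as a left ideal. The elements $\hbar^{-1}a_j$ generate $B$ over $A$. If we filter $B$ by degree in them, the associated graded ring is a quotient of a polynomial ring over $A$. So $B$ is Noetherian, and its completion along the central element $\hbar$ is flat over it. Finally $B[\hbar^{-1}]=A[\hbar^{-1}]$.
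\end{proof}

\begin{defn}
The \emph{specialization} of $M_2$ is $N=(\DD\otimes_AM_2)/\text{torsion}$.
\end{defn}

The module $N$ is complete, it is generated by the image $u$ of $u_2$, and $N/\hbar N$ is supported on $Z$. Finitely generated torsion $\DD$-modules are killed by a power of $\hbar$. So Lemma \ref{rees} shows that
\begin{equation}\label{isog}
\DD\Lt_AM_2\longrightarrow N\quad\text{is an isogeny.}
\end{equation}

\section{Regularity at infinity}\label{regularity}

We show that, locally in the Zariski topology, a harmless twist of $N$ is generated by an exponential $e^{F/\hbar}$ with $F$ algebraic.

\subsection{Two classical lemmas}

The first lemma is the relation between exponentials and nearby cycles that also underlies \cite{SS14}.

\begin{lem}\label{exp}
Let $U$ be a smooth connected affine variety, and let $F\in\OO(U)$ vanish at all its critical points. Put $E=D(U)[\hbar]\,e^{F/\hbar}\subset\OO(U)[\hbar^{\pm1}]e^{F/\hbar}$. Then $E/\hbar E$ is regular holonomic.
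\end{lem}
\begin{proof}
In this proof write $D=D(U)$. We may assume $F\neq0$. Put $\tau=\hbar^{-1}$, and let $\lambda$ be a variable. The map
\[\OO(U)[\tau]e^{\tau F}\to\OO(U)[F^{-1},\lambda]F^\lambda,\qquad \tau^ke^{\tau F}\mapsto\lambda(\lambda-1)\cdots(\lambda-k+1)F^{\lambda-k}\]
is injective and $D$-linear, and it carries $\tau\partial_\tau$ to $\lambda$. So we may regard $E_0=D[\lambda]F^\lambda$ as a submodule of $E[\hbar^{-1}]$. Put $E'=\sum_{k\ge0}\hbar^kE_0$.

By Kashiwara's coherence theorem \cite[Theorem 5.3]{Kas76}, $D[\lambda]F^\lambda$ is coherent over $D$ near $F^{-1}(0)$. The theorem is analytic, and its algebraic form follows by faithful flatness. Away from $F^{-1}(0)$ coherence is clear, because $dF\ne0$ there. Hence $E\subset E'\subset\hbar^{-c}E$ for some $c$, and $E/\hbar E$ is a subquotient of $E'/\hbar^{c+1}E'$. It thus suffices to treat $E'/\hbar E'$.

The element $F^{\lambda+1}$ corresponds to $Fe^{\tau F}=\hbar\cdot\tau\partial_\tau e^{\tau F}$. So $D[\lambda]F^{\lambda+1}\subset\hbar E_0$, and $E'/\hbar E'$ is a quotient of $D[\lambda]F^\lambda/D[\lambda]F^{\lambda+1}$. This module is killed by the $b$-function of $F$. By the functional equation, its primary component at a root $\lambda_0$ is a subquotient of $\OO(U)[F^{-1},\lambda]F^\lambda/(\lambda-\lambda_0)^m$ for large $m$. The latter is the direct image of a regular connection on $\{F\ne0\}$, so it is regular holonomic.
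\end{proof}

The second lemma is a form of the exactness principle behind the Darboux theorem of \cite{BBJ19}.

\begin{lem}\label{primitive}
Let $\widehat O$ be the completion of $\OO(L)$ along $Z$. Let $\theta$ be a closed 1-form with coefficients in $\widehat O$ whose pullback to the smooth locus of $Z_{\rm red}$ is zero. Then $\theta=dh$ for some $h\in\widehat O$ vanishing on $Z_{\rm red}$.
\end{lem}
\begin{proof}
By \cite[Ch.~IV, Theorem 1.1]{Har75}, the analytic de Rham complex completed along $Z$ resolves $\C_Z$, and the algebraic completed complex has the same cohomology. A local analytic primitive of $\theta$ restricts to a continuous function on $Z_{\rm red}$ that is locally constant on the smooth locus, hence locally constant. So there is a unique local primitive vanishing on $Z_{\rm red}$, and these primitives glue. Thus the class of $\theta$ vanishes analytically, and therefore algebraically. Take an algebraic primitive and subtract a constant on each connected component of $Z$.
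\end{proof}

\subsection{A normal form}

Let $\widehat A\subset\DD$ be the $I$-adic completion of $A$. We need a quantum Lagrangian neighbourhood theorem with a prescribed fibre direction; compare \cite[\S3]{GJS23}. By base change, the formation of $N/\hbar N$ commutes with replacing $X$ by an affine open subset. We call this \emph{shrinking}.

\begin{lem}\label{normal}
Let $z\in Z$. After shrinking around $z$, the identifications $M_1=\omega\hh$ and $\DD=D\hh$ can be changed, without changing them modulo $\hbar$, so that:
\begin{enumerate}
\item $u_1=v_1$ and $\widehat A=\prod_k\hbar^kD_{\le k}$;
\item under the induced isomorphism between the formal neighbourhoods of $L$ in $X$ and in $T^*L$, the Lagrangian $L_2$ is transverse to the cotangent fibre at $z$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose functions $x_1,\dots,x_n$ whose differentials cut out a Lagrangian subspace of $T_zX$ transverse to both $L_1$ and $L_2$. After shrinking, $\OO(L)$ is a standard \'etale $\C[x]$-algebra, that is, a localization of $\C[x,y]/(p)$ in which $\partial p/\partial y$ is invertible.

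Lift $x_i$ to $X_i\in\widehat A$. Suppose all $c_{ij}=\hbar^{-1}[X_i,X_j]$ have $I$-adic order at least $k$, and let $\bar c_{ij}\in D_{\le k}$ be their classes. Write elements of $D$ as polynomials in $\partial_1,\dots,\partial_n$. Then $-[x_i,-]$ is the partial derivative with respect to the variable $\partial_i$, and the Jacobi identity says that $(\bar c_{ij})$ is a closed 2-form in these variables. By the Poincar\'e lemma,
\[\bar c_{ij}=[x_i,y_j]-[x_j,y_i]\quad\text{with }y_i\in D_{\le k+1}.\]
Lift $y_i$ to $Y_i\in I^{k+1}$. Since $\hbar^{-1}[Y_i,Y_j]\in I^{2k+1}$, replacing $X_i$ by $X_i-Y_i$ raises the order of the $c_{ij}$. In the limit the $X_i$ commute.

These corrections do not alter the differentials $dx_i$ at $z$. This is automatic for $k\ge1$. For $k=0$ we have $\bar c_{ij}(z)=0$, and we choose $y_i=\frac12\sum_j\bar c_{ij}\partial_j$.

The same approximation, with 1-forms in place of 2-forms, lifts $y$ to an element commuting with all $X_i$. Newton's method corrects it to a root of $p$. We obtain an algebra section $\pi^*:\OO(L)\to\widehat A$. Now identify $\omega\hh$ with $M_1$ by $fv_1\mapsto u_1\pi^*(f)$, so that $\pi^*(f)$ acts as multiplication by $f$.

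For $a\in\widehat A$, every $(k+1)$-fold commutator of $a$ with elements $\pi^*(f)$ is divisible by $\hbar^{k+1}$. So the coefficient of $\hbar^k$ in the action of $a$ is a differential operator of order at most $k$. The resulting map $\widehat A\to\prod\hbar^kD_{\le k}$ is an isomorphism by Lemma \ref{rees}. It extends to an isomorphism $\widehat B\cong D\hh$ that agrees with the old one modulo $\hbar$. Claim (2) holds by the choice of the $x_i$.
\end{proof}

\subsection{The regularity theorem}

\begin{thm}\label{regular}
For a normalized pair, the $D$-module $N/\hbar N$ is regular holonomic.
\end{thm}
\begin{proof}
Fix $z\in Z$ and apply Lemma \ref{normal}. We shrink around $z$ whenever needed. Let $J\subset\widehat O$ be the ideal of the scheme $Z$. The ring $\widehat O\hh$ acts on $N$, because each $N/\hbar^kN$ is supported on $Z$.

\emph{Step 1: an equation for $u$.} By base change, $\widehat M_2=\widehat A\otimes_AM_2$ is torsion-free, and its reduction is the ring of functions on the completion of $L_2$ along $Z$. The projection $\pi$ to $L$ is the identity on $Z$, and its restriction to $L_2$ is \'etale at $z$. After shrinking, it identifies this reduction with $\widehat O$.

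The module $\widehat M_2$ is $I$-adically complete, and the ideal of $Z$ acts nilpotently on each $\widehat M_2/I^k\widehat M_2$. So $\widehat O\hh$ acts on $\widehat M_2$, compatibly with the map to $N$. Reducing modulo $\hbar$ shows that $\widehat M_2$ is free on $u_2$. Hence
\[\hbar\partial_iu=\theta_iu,\qquad \sum_i\theta_i\,dx_i=\theta^{(0)}+\hbar\theta^{(1)}+\hbar^2\theta^{(2)}+\cdots,\]
where the $\theta^{(k)}$ are 1-forms with coefficients in $\widehat O$. They are closed because the $\partial_i$ commute on $\widehat M_2$. The completion of $L_2$ is the graph of $\theta^{(0)}$, so the coefficients of $\theta^{(0)}$ generate $J$. By Lemma \ref{primitive}, $\theta^{(0)}=df$ with $f\in\widehat O$ vanishing on $Z_{\rm red}$.

\emph{Step 2: the first-order term.} Transposition with respect to $v_1$, combined with $\hbar\mapsto-\hbar$, is an anti-involution of $\prod\hbar^kD_{\le k}$. Its fixed elements define a Jordan splitting $s_0$. This splitting is the identity on functions on $L$, and it sends the fibre coordinate $p_i$ to $\hbar\partial_i+\frac\hbar2\dv_{v_1}\partial_i$.

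We compute the defects for $s_0$, using $v_1$ on $L_1$ and $\pi^*v_1$ on $L_2$. Evaluating \eqref{defect} on $p_i$ gives $\alpha_1=0$. After extending coefficients to $\widehat O$, evaluating it on $p_i-\partial_if$ gives $\alpha_2=\theta^{(1)}$. Write $s_0=s+\hbar\beta(\xi_{(-)})$ and $v_2=w\,\pi^*v_1$. The pair is normalized, so \eqref{rules} gives
\[\beta|_{L_1}=0,\qquad\theta^{(1)}=\tfrac12d\log w+\beta|_{L_2}.\]
In particular $\beta$ pulls back to zero on $Z$. Choose $w_0\in\OO(L)$ congruent to $w$ modulo $J$, and shrink so that it is invertible. By Lemma \ref{primitive},
\[\theta^{(1)}=\tfrac12d\log w_0+dh,\]
with $h\in\widehat O$ vanishing on $Z_{\rm red}$. Thus $e^{-h}\in\widehat O$ is defined.

\emph{Step 3: a twist.} The form $\eta=\frac12d\log w_0+\hbar\theta^{(2)}+\hbar^2\theta^{(3)}+\cdots$ is closed. Let $N'$ be $N$ with $\partial_i$ acting by $\nabla_i=\partial_i-\eta_i$. Then $N'/\hbar N'$ is the tensor product of $N/\hbar N$ with a regular rank one connection, so it suffices to treat $N'$. The element $u'=e^{-h}u$ generates $N'/\hbar N'$ and satisfies
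\[\hbar\nabla_iu'=(\partial_if)u'.\]

\emph{Step 4: an algebraic phase.} For $a\in J^{k-1}$ we have
\[a(\partial_if)u'=\hbar\big(\nabla_i(au')-(\partial_ia)u'\big).\]
The $\partial_if$ generate $J$, and both $a$ and $\partial_ia$ lie in $J^{k-2}$. By induction, $J^{2m}u'\subset\hbar^mN'$ for all $m$. Choose $F\in\OO(L)$ with $F-f\in J^4$. Since $N'$ is torsion-free and complete, the series
\[u''=\sum_{m\ge0}\frac{(F-f)^m}{m!\,\hbar^m}\,u'\]
converges: its $m$-th term lies in $\hbar^mN'$. We have $u''\equiv u'$ modulo $\hbar$, and termwise differentiation gives $\hbar\nabla_iu''=(\partial_iF)u''$.

As $F(z)=0$, we may remove the fibres of $F$ over its finitely many nonzero critical values. Let $E$ be as in Lemma \ref{exp}. After inverting $\hbar$, the annihilator of $e^{F/\hbar}$ is generated by the $\hbar\partial_i-\partial_iF$. So $e^{F/\hbar}\mapsto u''$ defines a map $E\to N'$, and it is surjective modulo $\hbar$. Lemma \ref{exp} finishes the proof.
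\end{proof}

\begin{rem}
The normalization cannot be dropped. On $T^*\mathbb A^1$, take both Lagrangians to be the zero section and $M_2=\C[x]\hh e^x$. Then $N/\hbar N=\C[x]e^x$ is irregular. The algebraic tensor product is torsion, while the analytic one has rank one.
\end{rem}

\section{Comparison with the DT sheaf}\label{comparison}

\subsection{The canonical quantization}

In this section sheaves are taken in the analytic topology. The volume form $v_i$ determines a square root $\omega_{L_i}^{1/2}$ of the canonical bundle, with a global generator $\sqrt{v_i}$. Let $\phi$ be the DT sheaf of the Lagrangian intersection $Z$ with this orientation \cite{Bus14,BBDJS15}. A coherent torsion-free module over a star algebra is \emph{simple along} a Lagrangian if its reduction is a line bundle on that Lagrangian. We use three known results.

\begin{enumerate}
\item[(Q1)] (\cite[\S\S6.1--6.2]{KS12}, \cite{Pol08}) Star algebras quantizing the symplectic manifold $S$ are locally isomorphic. Their automorphisms are locally inner, and their centre is the constant sheaf $\kk$. Two modules simple along the same Lagrangian are locally isomorphic, and their endomorphisms form the constant sheaf $\kk$.
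\item[(Q2)] (\cite{PS04}, \cite{DS07}) There is a canonical algebroid $\mathsf W$ quantizing $\OO_S$. It has a canonical right module $\mathsf M_1$ and left module $\mathsf M_2$, simple along $L_1$ and $L_2$, with symbol isomorphisms $\mathsf M_i/\hbar\cong\omega_{L_i}^{1/2}$. We use the $\kk$-lattices of order zero. In each chart, the operators with zero subprincipal symbol form a Jordan splitting $s_{\mathsf W}$. Symbols of generators solve the transport equation \cite[\S4]{DS07}. In our terms, a generator with symbol $\sqrt{v_i}$ has zero defect with respect to $s_{\mathsf W}$ and $v_i$.
\item[(Q3)] (\cite[Theorem A]{GS26}) There is an isomorphism of perverse sheaves
\[(\mathsf M_1\Lt_{\mathsf W}\mathsf M_2)[\hbar^{-1}]\cong\phi\otimes\KK.\]
\end{enumerate}

The bidifferential formulas for $A$ and $M_1$ define a star algebra $\mathcal A=\OO_S^{\rm an}\hh$ and a module $\mathcal M_1=\omega_L^{\rm an}\hh$. By Nakayama's lemma, as in base change, $\mathcal M_2=\mathcal A\Lt_AM_2$ is a module simple along $L_2$. Put
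\[\mathcal K=\mathcal M_1\Lt_{\mathcal A}\mathcal M_2=\mathcal M_1\Lt_AM_2.\]

\subsection{Removing the twist}

We impose two further hypotheses.
\begin{enumerate}
\item[(H1)] The mixed Hodge structure on $\rmH^2(X,\Q)$ has weights at least $3$.
\item[(H2)] Some automorphism $\iota$ of the quantized pair preserves each $v_i$ up to a scalar and acts by $-1$ on each $\rmH^1(L_i,\Q)$.
\end{enumerate}
If both groups $\rmH^1(L_i,\Q)$ vanish, (H2) holds with $\iota$ the identity.

\begin{prop}\label{untwist}
Under (H1) and (H2), $\mathcal K[\hbar^{-1}]\cong\phi\otimes\KK$.
\end{prop}
\begin{proof}
By (Q1), the local equivalences $\Psi:\mathcal A\simeq\mathsf W$ form a $\kk^\times$-gerbe $\mathfrak G$ on $S$. Near a point of $L_i$, consider pairs $(\Psi,\psi_i)$, where $\psi_i:\mathcal M_i\cong\mathsf M_i$ is an isomorphism over $\Psi$. Such pairs exist, and any two are uniquely isomorphic. They therefore glue to a trivialization of $\mathfrak G|_{L_i}$.

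On $Z$ the two trivializations differ by a $\kk^\times$-torsor $\mathcal T$, whose sections are the isomorphism classes of triples $(\Psi,\psi_1,\psi_2)$. Each section determines a local isomorphism $\mathcal K\cong\mathsf M_1\Lt_{\mathsf W}\mathsf M_2$. Morphisms of perverse sheaves glue, so by (Q3) it suffices to prove that $\mathcal T$ is trivial. We treat the two factors of $\kk^\times=\C^\times\times\exp(\hbar\kk)$ separately.

\emph{The constant factor.} Reduce the isomorphism attached to a triple modulo $\hbar$ and take $\rmH_0$. This gives a map
\[\OO_Z\to(\omega_{L_1}^{1/2}\otimes\omega_{L_2}^{1/2})|_Z,\qquad 1\mapsto\chi\sqrt{v_1}\sqrt{v_2}.\]
In a chart, let $e^{h_i}\sqrt{v_i}$ be the symbol of $\psi_i(u_i)$, and write $\Psi s=s_{\mathsf W}+\hbar\beta(\xi_{(-)})$. Then $\chi=e^{h_1+h_2}$. The defects of the $u_i$ vanish, so (Q2) and \eqref{rules} give
\[\beta|_{L_1}-dh_1=0,\qquad\beta|_{L_2}+dh_2=0.\]
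Hence $\chi$ is locally constant on $Z_{\rm red}$. The map $\chi:\mathcal T\to\C^\times$ trivializes the $\C^\times$-torsor induced by $\mathcal T$.

\emph{The unipotent factor.} There remains a class $c\in\rmH^1(Z,\Q)\otimes_\Q\hbar\kk$. Consider the Mayer--Vietoris sequence of mixed Hodge structures
\[\rmH^1(L_1,\Q)\oplus\rmH^1(L_2,\Q)\to\rmH^1(Z,\Q)\xrightarrow{\delta}\rmH^2(L_1\cup L_2,\Q).\]
The gerbe $\mathfrak G|_{L_1\cup L_2}$ is glued from two trivial gerbes along $\mathcal T$. So $\delta c$ is the restriction of a class on $S$.

We use two theorems of Deligne \cite{Del}. The first cohomology of any variety has weights at most $2$. For smooth $S$, the subspace $W_2\rmH^2(S,\Q)$ is the image of the cohomology of any smooth compactification. Choosing a compactification that contains $X$, we see from (H1) that $\rmH^2(S,\Q)$ has weights at least $3$. Hence the images of $\rmH^1(Z,\Q)$ and $\rmH^2(S,\Q)$ in $\rmH^2(L_1\cup L_2,\Q)$ meet in zero. Thus $\delta c=0$.

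It follows that $c$ comes from $L_1$ and $L_2$, so $\iota^*c=-c$ by (H2). On the other hand $\iota^*c=c$, because $\iota$ preserves the pair and the objects in (Q2) are canonical. Therefore $c=0$.
\end{proof}

\subsection{The algebraic comparison}

Write $\DR=\omega_L^{\rm an}\Lt_D(-)$. By the Riemann--Hilbert correspondence \cite[Ch.~7]{HTT08}, there is a unique regular holonomic $D$-module $\Phi$ with $\DR(\Phi)=\phi$, and $\omega\Lt_D\Phi\simeq\mathrm R\Gamma(Z,\phi)$.

\begin{thm}\label{general}
For a normalized pair satisfying (H1) and (H2), there is an isogeny of $\DD$-modules $N\to\Phi\hh$. Consequently there is an isogeny
\[M_1\Lt_AM_2\longrightarrow\mathrm R\Gamma(Z,\phi)\otimes\kk.\]
\end{thm}
\begin{proof}
Put $\mathcal F=\mathcal M_1\Lt_\DD N$, so that $\mathcal F\Lt\kk/\hbar^n=\DR(N/\hbar^nN)$. Since $N/\hbar N$ is holonomic, $\mathcal F$ is a constructible complex of $\kk$-modules with the same microsupport as $\DR(N/\hbar N)$ \cite[\S\S1, 3]{DGS11}. In particular it is constructible for an algebraic stratification. By \eqref{isog} and Proposition \ref{untwist}, $\mathcal F[\hbar^{-1}]\cong\phi\otimes\KK$.

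For algebraically constructible complexes, forming $\Hom$ commutes with inverting $\hbar$. So there are maps $\mathcal F\rightleftarrows\phi\otimes\kk$ whose two composites are both $\hbar^m$, for some $m$. Reduce them modulo $\hbar^n$. By Theorem \ref{regular}, each $N/\hbar^nN$ is regular holonomic, and $\DR$ is fully faithful on such modules. We obtain compatible $\kk$-linear maps
\[N/\hbar^nN\rightleftarrows\Phi\otimes\kk/\hbar^n\]
with composites $\hbar^m$. Their limit gives the first claim. For the second, apply $M_1\Lt_\DD(-)$ to the isogenies $\DD\Lt_AM_2\to N\to\Phi\hh$.
\end{proof}

\section{Internal derived skein module}\label{internal}

Let $G$ be connected reductive and let $\Sigma$ have genus $g$. Put
\[A^0=\Skalg^\Int_\hbar(\Sigma^\circ),\qquad M_i^0=\Sk^\Int_\hbar(H_i),\]
\[X=\Hom(\pi_1\Sigma^\circ,G),\qquad L_i=\Hom(\pi_1H_i,G).\]
An element of $A^0$ is represented by a ribbon graph diagram on $\Sigma^\circ$ with ends on a marked boundary interval, together with a vector in the tensor product of the labels of the ends. Let $\OO_\hbar$ be the internal skein algebra of the annulus. Its counit $\varepsilon:\OO_\hbar\to\kk$ is induced by embedding the annulus in a disk. We recall the following from \cite{BZBJ18} and \cite[\S\S2--4]{GJS23}.

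\begin{enumerate}
\item[(S1)] A system of $a$- and $b$-cycles gives $2g$ algebra maps $\OO_\hbar\to A^0$ and a linear isomorphism $A^0\cong\OO_\hbar^{\otimes2g}\cong\OO(G^{2g})\otimes\kk$. The algebra $A^0$ quantizes the Fock--Rosly bracket on $X\cong G^{2g}$. The bivector of this bracket is a constant linear combination of wedge products of left- and right-invariant vector fields on the factors \cite{FR99}.
\item[(S2)] Suppose the $b$-cycles bound disks in $H_i$. Then $M_i^0\cong\OO_\hbar^{\otimes g}$ is generated by the empty skein $u_i$, on which each $b$-cycle copy of $\OO_\hbar$ acts through $\varepsilon$. It quantizes $L_i=\{b_1=\dots=b_g=1\}\cong G^g$, which is Lagrangian in the symplectic locus $S$.
\end{enumerate}

The products and actions are built from Drinfeld twists and $R$-matrices, which act by series of invariant differential operators. So the completions $A,M_1,M_2$ of $A^0,M_1^0,M_2^0$ form a quantized Lagrangian pair, with $Z=R_G(M)$.

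Let $v_i$ be a bi-invariant volume form on $L_i\cong G^g$. As in \cite[\S5.3]{GJS23} and \cite{GS26}, $\phi_R$ is the DT sheaf of the intersection $L_1\cap L_2$. We always orient it by $v_1$ and $v_2$. We write $\phi_\Loc$ for the perverse sheaf on $\Loc_G(M)$ whose pullback, shifted by $\dim G$, is $\phi_R$.

\begin{prop}\label{skeinnormal}
This pair is normalized, with volume forms $v_1,v_2$, and it satisfies (H1) and (H2).
\end{prop}
\begin{proof}
\emph{A natural Jordan splitting.} Work modulo $\hbar^2$, where the Drinfeld associator is trivial. By \cite{Dri90}, our ribbon category is then $\mathrm{Rep}(G)\otimes\kk/\hbar^2$ with its usual tensor product and duality, and with braiding $\mathrm{flip}\circ(1+\frac\hbar2t)$. The forgetful functor has tensor structure $1+\hbar r$ with $r\in\Lambda^2\fg$. So the product in $A/\hbar^2$ is
\[ab=a\bullet b+\hbar\,r(a,b),\]
where $\bullet$ is stacking with the ordinary tensor product of vectors, and $\fg$ acts on $\OO(X)$ by conjugation.

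Let $\sigma_0$ switch all crossings of a diagram and send $\hbar$ to $-\hbar$. This respects the skein relations, since $\hbar\mapsto-\hbar$ exchanges the braiding with its inverse. The diagrams of $\sigma_0(a\bullet b)$ and $\sigma_0(b)\bullet\sigma_0(a)$ differ only by a crossing of the ends of $a$ with the ends of $b$. Hence
\[\sigma_0(a\bullet b)=\sigma_0(b)\bullet\sigma_0(a)+2\gamma\hbar\,t(a,b)\]
for a universal constant $\gamma$. The Casimir operator $C$ of $t$ satisfies $C(ab)=C(a)b+aC(b)+2t(a,b)$ on $\OO(X)$. So $\sigma=\sigma_0-\gamma\hbar C$ reverses the product $\bullet$.

The map $\sigma$ is the identity modulo $\hbar$ and sends $\hbar$ to $-\hbar$. So each $f\in\OO(X)$ has a unique $\sigma$-fixed lift $s(f)$. By uniqueness,
\[s(f)\bullet s(f')+s(f')\bullet s(f)=2s(ff').\]
Since $r$ is antisymmetric, $s$ is a Jordan splitting of $A$. Its construction involves no choice of cycles, and it commutes with embeddings of surfaces that preserve the marked interval.

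\emph{The defects vanish.} Fix $i$ and choose cycles as in (S2). The ideal of $L_i$ is generated by the functions $f(b_j)$ with $f\in\OO(G)$ and $f(1)=0$. By naturality for the embedding of the annulus in $\Sigma^\circ$, the element $s(f(b_j))$ acts on $u_i$ by $\varepsilon(s(f))$. By naturality for its embedding in the disk, $\varepsilon(s(f))=f(1)=0$.

Along $L_i$ we have $b_j=1$. So by (S1), the Hamiltonian vector field of $f(b_j)$ restricts to a constant combination of invariant vector fields on $G^g$. It therefore has zero divergence. Both terms of \eqref{defect} vanish, and $\alpha_i=0$.

\emph{The hypotheses.} The group $\rmH^2(G^{2g},\Q)=\Lambda^2\rmH^1(G^{2g},\Q)$ is pure of weight $4$, which gives (H1). Let $w_0$ be the longest element of the Weyl group, and let $\iota$ be the pinned automorphism of $G$ acting on weights by $-w_0$. It lifts to a ribbon Hopf automorphism of $U_\hbar\fg$, so it acts on the pair. It inverts $G/[G,G]$, so it acts by $-1$ on $\rmH^1(G^g,\Q)$. This gives (H2).
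\end{proof}

\begin{thm}\label{framed}
Let $G$ be connected reductive and $M$ a connected closed oriented 3-manifold. There is an isogeny
\[\widehat{\SSk}{}^\Int_\hbar(M-\mathbb B)\longrightarrow\mathrm R\Gamma(R_G(M),\phi_R)\otimes\kk.\]
\end{thm}
\begin{proof}
The map $M_1^0\Lt_{A^0}M_2^0\to M_1\Lt_AM_2$ is a quasi-isomorphism modulo $\hbar$. Its target is complete, because $M_2$ has a resolution by free $A$-modules of finite rank. So the target is the completion of \eqref{defint}. Now apply Proposition \ref{skeinnormal} and Theorem \ref{general}.
\end{proof}

\section{Filling in the 3-handle}\label{handle}

In this section $G$ is semisimple and $g\ge2\dim G$.

\subsection{A resolution over the skein category}

\begin{lem}\label{flat}
The moment maps $G^{2g}\to G$ and $T^*G^g\to\fg^*$ for the conjugation actions are flat.
\end{lem}
\begin{proof}
A nonzero element of $\fg$ has a centralizer of positive codimension. So the tuples in $G^m$ with positive-dimensional stabilizer have codimension at least $m-\dim G+1$. For $m\ge g$ this exceeds $\dim G$. Both maps are submersions at points with finite stabilizer. Hence all their fibres have the expected dimension.
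\end{proof}

\begin{lem}\label{noeth}
The algebra $A^0$ is Noetherian. In particular $A$ is flat over $A^0$, and $A\otimes_{A^0}M_2^0=M_2$.
\end{lem}
\begin{proof}
Let $V$ be a faithful self-dual representation containing the trivial one. Let $F_n\subset A^0$ be spanned by the tensors whose $2g$ factors are matrix coefficients of $V^{\otimes n}$. This is an exhaustive algebra filtration by direct summands of finite rank. Modulo $\hbar$, the Rees algebra $\bigoplus F_n$ is commutative and generated by $F_1$. So its associated graded ring for the $\hbar$-adic filtration is Noetherian. Each $F_n$ is complete, so graded one-sided ideals of $\bigoplus F_n$ are finitely generated. Hence $A^0$ is Noetherian.
\end{proof}

The DG category $\SSkcat_\hbar(\Sigma)$ is connective, and its $\rmH_0$ is the ordinary skein category $\Skcat_\hbar(\Sigma)$. Its Hom complexes are derived quantum Hamiltonian reductions \cite[\S3.5]{Bai26}. Modulo $\hbar$ they are
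\[\big((\OO(X)\Lt_{\OO(G)}\C)\otimes V^*\otimes W\big)^G.\]
By Lemma \ref{flat} these lie in degree $0$. So the Hom complexes have torsion-free $\rmH_0$, and $\hbar$ acts invertibly on their higher homology. Truncation to $\Skcat_\hbar(\Sigma)$ is therefore a quasi-equivalence modulo $\hbar$. To compute the completion of \eqref{defsk}, we may thus tensor over the ordinary skein category.

Let $\mu:\OO_\hbar\to A^0$ be the quantum moment map, and let $\kappa:\OO_\hbar\to U_\hbar\fg$ be the homomorphism given by the double braiding. We use the following description, from \cite{BZBJ18a} and \cite[\S\S1, 2, 4]{GJS23}.
\begin{enumerate}
\item[(S3)] Modules over $\Skcat_\hbar(\Sigma)$ are the strongly equivariant $A^0$-modules, namely the equivariant ones on which $\mu(x)$ acts as $\kappa(x)$. The representable modules are $P_V=A^0\otimes_{\OO_\hbar}V$. Tensoring with $\underline{\Sk}_\hbar(H_1)$ is the functor $T(P)=(M_1^0\otimes_{A^0}P)^{\rm inv}$, and $T(P_V)=(M_1^0\otimes V)^{\rm inv}$.
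\end{enumerate}
By Lemma \ref{noeth}, $M_2^0$ has a resolution $P_\bullet$ by modules $P_V$ with $V$ of finite rank. Then
\begin{equation}\label{TP}
\widehat{\SSk}_\hbar(M)\simeq\widehat{T(P_\bullet)}.
\end{equation}

\subsection{Specializing the resolution}

For a finitely generated $A^0$-module $P$, put $\nu(P)=(\DD\otimes_{A^0}P)/\text{torsion}$. Let $Q_\bullet=\nu(P_\bullet)$. By Lemmas \ref{rees} and \ref{noeth}, the augmentation $Q_\bullet\to N$ is an isogeny. Let $U\fg\to D$ be given by the conjugation action on $L=G^g$.

\begin{lem}\label{induced}
Write $\bar V=V/\hbar V$. Then $\nu(P_V)\cong(D\otimes_{U\fg}\bar V)\hh$, and
\[\widehat{\SSk}_\hbar(M)\simeq M_1\otimes_\DD Q_\bullet.\]
\end{lem}
\begin{proof}
Put $\mathfrak m=\varepsilon^{-1}(\hbar\kk)$ and $B_G=\bigcup_k\hbar^{-k}\mathfrak m^k$. If $x\in\ker\varepsilon$ reduces to $f\in\OO(G)$, then $\hbar^{-1}\kappa(x)$ reduces, up to sign, to the element of $\fg$ dual to $df_1$ under $t$. The proof of Lemma \ref{rees}, with $U\fg$ in place of $D$, shows that $\kappa$ extends to an isomorphism $\widehat{B_G}\cong U_\hbar\fg$.

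The boundary of $\Sigma^\circ$ bounds a disk in $H_1$, so $u_1\mu(x)=\varepsilon(x)u_1$. Thus $\mu(\mathfrak m)\subset I$, and $\mu$ extends to a map $B_G\to B$. Completing, we obtain
\[\tilde\mu:U\fg\hh\cong U_\hbar\fg\to\DD,\qquad\tilde\mu\circ\kappa=\mu.\]

For $y\in\fg$, the reduction of $\tilde\mu(y)$ is a first-order operator. Its symbol is the conjugation vector field of $y$, by the moment map equation. The operator kills $v_1$, as does that vector field, so the two are equal. The $\fg$-module $D$ is locally finite, so $\rmH^1(\fg,D)=0$ by Whitehead's lemma. Hence $\tilde\mu|_\fg$ is conjugate, by an element of $1+\hbar\DD$, to the undeformed map $\fg\to D$.

The surjection $\DD\otimes_{\OO_\hbar}V\to\DD\otimes_{B_G}V$ has torsion kernel. Submodules of finitely generated $\DD$-modules are closed, so its target equals
\[\DD\otimes_{U_\hbar\fg}V\cong(D\otimes_{U\fg}\bar V)\hh.\]
This module is torsion-free, which proves the first claim.

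There is a natural map $T(P)\to M_1\otimes_\DD\nu(P)$. For $P=P_V$, its source is a free $\kk$-module and its target is $(\omega\otimes\bar V)_\fg\hh$. Modulo $\hbar$ it is the isomorphism from invariants to coinvariants. So the target is the completion of the source, and the second claim follows from \eqref{TP}.
\end{proof}

D-modules on $[L/G]$ are the strongly equivariant $D$-modules. Let $\Gamma$ be renormalized de Rham cohomology of this stack, in the perverse normalization:
\[\Gamma(E)=(\omega\Lt_DE)\Lt_{\rmH_\bullet(G)}\C.\]
We use two properties \cite[\S\S7, 9]{DG13}. First, $\Gamma$ is right $t$-exact, with $\rmH_0\Gamma(E)=\omega\otimes_DE$ for a module $E$. Second, on a D-module induced from a vector bundle on the stack, $\Gamma$ computes the coherent cohomology of that bundle.

By Lemma \ref{flat}, $D\Lt_{U\fg}\bar V=D\otimes_{U\fg}\bar V$, so this module is induced. Since $L$ is affine and $G$ is reductive, it follows that
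\begin{equation}\label{acyclic}
\Gamma(D\otimes_{U\fg}\bar V)=(\omega\otimes\bar V)_\fg\quad\text{in degree }0.
\end{equation}

\begin{thm}\label{equivariant}
Let $G$ be semisimple and $M$ a connected closed oriented 3-manifold. For every $i$ there is an isogeny
\[\rmH_i\big(\widehat{\SSk}_\hbar(M)\big)\longrightarrow\rmH^{-i}_\Delta(\Loc_G(M),\phi_\Loc)\otimes\kk.\]
\end{thm}
\begin{proof}
Theorem \ref{general} gives isogenies $Q_\bullet\to N\to\Phi\hh$. The terms of $Q_\bullet/\hbar^n$ are strongly equivariant by Lemma \ref{induced}. So is $\Phi$, being a subquotient of $Q_0/\hbar^n$ for large $n$. As $G$ is connected, all $D$-linear maps between these modules are equivariant. We obtain a map
\begin{equation}\label{limit}
\mathrm{Rlim}\,\Gamma(Q_\bullet/\hbar^n)\longrightarrow\mathrm{Rlim}\,\Gamma(\Phi)\otimes\kk/\hbar^n.
\end{equation}
By \eqref{acyclic} and Lemma \ref{induced}, its source is $M_1\otimes_\DD Q_\bullet\simeq\widehat{\SSk}_\hbar(M)$. By the Riemann--Hilbert correspondence, $\Gamma(\Phi)$ is the renormalized cochain complex of $\phi_\Loc$. Its homology is finite-dimensional in each degree, so the target is $\Gamma(\Phi)\otimes\kk$.

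It remains to see that \eqref{limit} is an isogeny. The cone $C$ of $Q_\bullet\to\Phi\hh$ is a connective complex of torsion-free modules, and each $\rmH_j(C)$ is killed by some $\hbar^{m_j}$. So $\rmH_j(C/\hbar^n)$ is killed by $\hbar^{m_j+m_{j-1}}$ for every $n$. By right $t$-exactness, $\rmH_i\Gamma(C/\hbar^n)$ receives contributions only from $0\le j\le i$. It is therefore killed by a power of $\hbar$ that does not depend on $n$. The Milnor sequence gives the same conclusion for the cone of \eqref{limit}.
\end{proof}

\begin{rem}
For $M=S^3$ and $M=S^2\times S^1$, the DT side is $\rmH_\bullet(BG)$ and $\rmH_\bullet(G)\otimes\rmH_\bullet(BG)$ respectively. This agrees with the computations in \cite[\S4]{Bai26}.
\end{rem}

\section{Consequences for the conjectures}\label{consequences}

We now return to skein modules without completion. Recall that a $\kk$-module is \emph{divisible} if $\hbar$ acts surjectively on it, and that divisible modules are injective.

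\begin{thm}\label{ordinary}
Let $G$ be connected reductive, let $M$ be a connected closed oriented 3-manifold, and put $d=\dim\rmH^0(R_G(M),\phi_R)$. Then
\[\Sk_\hbar(M)\cong\kk^d\oplus Y_{\rm tors}\oplus Y_{\rm div},\]
where $Y_{\rm tors}$ is killed by a power of $\hbar$ and $Y_{\rm div}$ is divisible. Consequently:
\begin{enumerate}
\item $\Hom_\kk(\Sk_\hbar(M),\kk)$ is free of rank $d$.
\item For generic $q$, $\dim\Sk_G(M)\ge d$. Equality holds if and only if $Y_{\rm div}$ is torsion.
\end{enumerate}
\end{thm}
\begin{proof}
Let $C$ be the complex \eqref{defint}. By Theorem \ref{framed}, $\rmH_0(\widehat C)$ is the sum of $\kk^d$ and a module killed by a power of $\hbar$. The cone of $C\to\widehat C$ vanishes modulo $\hbar$, so its homology groups are $\KK$-vector spaces. Hence $\rmH_0(C)\to\rmH_0(\widehat C)$ has divisible kernel, and its cokernel is a $\KK$-vector space. That cokernel is a quotient of $\kk^d$, so it is zero. The kernel splits off, and $\rmH_0(C)$ has the stated form.

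By \cite[Theorem 2 and Corollary 1]{GJS23}, $\Sk_\hbar(M)=\rmH_0(C)^{\rm inv}$, and the inclusion of this direct summand becomes an isomorphism over $\KK$. So its complement is torsion. Splitting off maximal divisible submodules shows that $\Sk_\hbar(M)$ has the stated form with the same $d$. Claim (1) is immediate. Claim (2) follows from $\Sk_G(M)\otimes\KK=\Sk_\hbar(M)[\hbar^{-1}]$.
\end{proof}

\begin{cor}
Conjecture \ref{conj}(1) holds whenever $\Sk_\hbar(M)$ is a direct sum of cyclic modules. In particular it holds for $G=\mathrm{SL}_2$ whenever the Kauffman bracket skein module of $M$ is tame in the sense of \cite{DKS25}, with no assumption on the character scheme.
\end{cor}
\begin{proof}
A direct sum of cyclic $\kk$-modules has no nonzero divisible submodule. A tame module is by definition a direct sum of cyclic modules over the Laurent polynomial ring, and this persists after extension of scalars to $\kk$.
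\end{proof}

\begin{cor}
Let $C$ be the complex \eqref{defint}, or the complex \eqref{defsk} with $G$ semisimple. The map from $\rmH_\bullet(C)[\hbar^{-1}]$ to DT cohomology given by Theorem \ref{framed} or \ref{equivariant} is an isomorphism if and only if no $\rmH_i(C)$ has a nonzero divisible submodule. In that case Conjecture \ref{conj}(2), respectively (3), holds for $M$.
\end{cor}
\begin{proof}
Let $C'$ be the cone of $C\to\widehat C$. Its homology groups are $\KK$-vector spaces, and the map is an isomorphism exactly when they vanish. By the comparison theorems, each $\rmH_i(\widehat C)$ is the sum of a finite free module and a module killed by a power of $\hbar$. Such a module has no nonzero divisible submodule or quotient. This proves ``only if''. Conversely, the hypothesis forces every map $\rmH_i(C')\to\rmH_{i-1}(C)$ to vanish. Then $\rmH_i(C')$ is a divisible quotient of $\rmH_i(\widehat C)$, so it is zero.
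\end{proof}

\begin{rem}
The example in Section \ref{why} shows that divisible classes do occur for general Lagrangian pairs. Whether they occur for a given 3-manifold is invisible modulo every power of $\hbar$, and the methods of this paper do not decide it.
\end{rem}

\end{document}
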